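# Falconer's distance problem for smooth metrics and for random norms

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, dim is Hausdorff dimension. Hofmann and Iosevich [HI] proved that if $E\subset\mathbb R^2$ is compact and $\dim E>1$, then for almost every ellipse the corresponding distance set of $E$ has positive measure. They noted the same for random linear images of any smooth curved norm, and raised the case of Riemannian surfaces.

To our knowledge, the best results so far are the following.

* **Ellipses.** OpenAI [OA] proved Falconer's conjecture for the Euclidean metric in 2026; see also [ILLLR, BIY]. This covers every ellipse.
* **Other metrics.** Positive measure is known for $\dim E>5/4$, even for a pinned distance set. This is due to Guth, Iosevich, Ou and Wang [GIOW] for smooth planar norms with nonvanishing curvature, and to Iosevich, Liu and Xi [ILX] for Riemannian surfaces. The sharp Riemannian threshold is listed as open in [BIY].
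* **Intervals.** In $\mathbb R^d$, the distance set of a smooth curved norm contains an interval if $\dim E>(d+1)/2$ [MS, IMT]. In the Euclidean plane, some pinned distance set does if $\dim E>7/4$ [BFOP]. For almost every member of a transversal family of maps, the theorem of Peres and Schlag [PS] requires $\dim E>2$.

Our first theorem removes the randomness from [HI] for all smooth metrics, at the sharp threshold.

**Theorem A.** *Let $\operatorname{dist}(x,y)$ be either*

1. *the distance on a connected smooth Riemannian surface, or on a connected smooth strongly convex Finsler surface; or*
2. *$N(y-x)$, where $N$ is a norm on $\mathbb R^2$ whose unit circle contains a $C^\infty$ arc that is not a segment.*

*If $E$ is compact and $\dim E>1$, then $\{\operatorname{dist}(x,y):x,y\in E\}$ has positive Lebesgue measure.*

This includes every smooth norm and every $\ell^p$ norm with $1<p<\infty$. The statement is false for every polygonal norm [KL]. Hence a piecewise smooth planar norm satisfies Falconer's conjecture if and only if its unit ball is not a polygon.

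Our second theorem shows that randomness gives much more than positive measure. Let $N_0$ be a smooth norm on $\mathbb R^d$, $d\ge2$, with positively curved unit sphere. Let $\mathcal P_m$ be the space of real forms of degree $2m$. Put
$$N(y)=N_0(y)+|y|\sum_{m\ge1}P_m(y/|y|),\tag{1.1}$$
where the $P_m$ are independent and uniformly distributed in centred balls of $\mathcal P_m$. We take the radii so small that, even after doubling them, the series converges in $C^\infty$ on the sphere and $N$ is a norm with $N_0/2\le N\le 2N_0$.

**Theorem B.** *Let $E\subset\mathbb R^d$ be compact with $\dim E>1$. Almost surely, for every $x\in\mathbb R^d$, the set $\{N(y-x):y\in E\}$ contains an interval.*

Section 7 shows that the threshold 1 is sharp in both theorems, and that random ellipses do not suffice in Theorem B. Theorem A makes no claim about pinned distances.

**Sources of the method.** Theorem A uses the multiscale scheme of [OA], as presented in [ILLLR, BIY]. The directional tests, the two energies, the cuts from both ends, the two-depth potential and the reversed stationary phase come from those papers, which build on [KS, GIOW, O]. The new step is to replace plane waves by distances to a curve separating two pieces of $E$. The induction then closes for an arbitrary curved phase, without translation invariance. Theorem B is proved differently, by combining a multilinear estimate, in the spirit of the broad–narrow method [BG], with a survival argument. Both proofs are self-contained.

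A measure is *$\alpha$-Frostman* if $\mu(B(x,r))\lesssim r^\alpha$. We always write $\alpha=1+\sigma$ and may assume $0<\sigma<1$.

## 2. Reduction to curved phases

A smooth real function $\psi(x,z)$, with $x\in\mathbb R^2$ and $z\in\mathbb R$, is a *curved phase* at a point if $v=\nabla_x\psi$ satisfies there
$$\det(v,\partial_zv)\ne0,\qquad \det(\partial_zv,\partial_z^2v)\neq0 .$$

**Theorem 2.1.** *Let $\psi_1,\psi_2$ be curved phases at $(x_0,0)$ and $(y_0,0)$. Suppose $0$ is a nondegenerate critical point of $\psi_1(x_0,\cdot)-\psi_2(y_0,\cdot)$. For $(x,y)$ near $(x_0,y_0)$, let $\zeta(x,y)$ be the nearby critical point and $\Phi(x,y)$ the critical value. If $\mu_1,\mu_2$ are $\alpha$-Frostman probability measures, $\alpha>1$, supported sufficiently near $x_0,y_0$, then $\Phi_*(\mu_1\times\mu_2)$ is absolutely continuous.*

**Proof of Theorem A.** Take an $\alpha$-Frostman measure $\mu$ on $E$, and choose distinct $x_0,y_0\in\operatorname{supp}\mu$ as follows. In case 1, choose them in a small geodesically convex neighbourhood, where the distance is smooth off the diagonal. In case 2, choose them so that $y_0-x_0$ points into an open smooth arc of nonzero curvature. This is possible, since otherwise $\operatorname{supp}\mu$ lies on a Lipschitz graph.

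Let $\gamma$ be a smooth curve crossing the geodesic (or segment) from $x_0$ to $y_0$ transversally at its midpoint $\gamma(0)$. Put
$$\psi_1(x,z)=\operatorname{dist}(x,\gamma(z)),\qquad\psi_2(y,z)=-\operatorname{dist}(\gamma(z),y).$$
Let $N$ be the norm at $x_0$, and $u(z)$ the unit initial velocity from $x_0$ to $\gamma(z)$. Transversality gives $u'\ne0$. By the first variation formula, $v:=-\nabla_x\psi_1(x_0,z)=\nabla N(u)$. Homogeneity and curvature give
$$v\cdot u=1,\qquad v'\cdot u=0,\qquad v''\cdot u=-v'\cdot u'=-\nabla^2N(u)[u',u']\ne0 .$$
So $\psi_1$ is curved. The same argument with terminal velocities applies to $\psi_2$.

For $(x,y)$ near $(x_0,y_0)$, the geodesic from $x$ to $y$ crosses $\gamma$ at a parameter $\zeta(x,y)$ depending smoothly on $(x,y)$. There $\psi_1-\psi_2$ attains its minimum, which is $\operatorname{dist}(x,y)$. Differentiating the critical point equation in $x$ gives
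$$\partial_z\nabla_x\psi_1+\partial_z^2(\psi_1-\psi_2)\,\nabla_x\zeta=0 .$$
The first term is nonzero, so the critical point is nondegenerate. Apply Theorem 2.1 to normalized restrictions of $\mu$. ∎

**Normalization.** Fix a small open interval $Z\ni0$. Shrink and rescale the neighbourhoods of $x_0,y_0$ so that each $\mu_i$ lives on $[0,1)^2$ and the following hold for points of $[-1,2]^2$.

First, $|\partial_z^2(\psi_1-\psi_2)|\gtrsim1$ on $Z$, and $\zeta$ takes values in a compact interval $J_0\subset Z$.

Second, let $\psi$ be either phase, and put $\varphi=\varphi_{x,x'}=\psi(x,\cdot)-\psi(x',\cdot)$ for $x\neq x'$. Then $|\varphi^{(k)}|\lesssim_k|x-x'|$, and for $k=0$ and $k=1$,
$$\inf_Z|\varphi^{(k)}|\gtrsim|x-x'|\quad\text{or}\quad\inf_Z|\varphi^{(k+1)}|\gtrsim|x-x'|.\tag{2.1}$$
Indeed, $\varphi^{(k)}(z)$ is the scalar product of $x-x'$ with a vector close to the value of $\partial_z^k\nabla_x\psi$ at the base point. Consequently
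$$|\{z\in Z:|\varphi^{(k)}(z)|\le\eta\}|\lesssim\eta/|x-x'|\qquad(k=0,1).\tag{2.2}$$

By (2.1), $\varphi_{x,x'}$ has at most one critical point in $Z$. When it exists, we again call it $\zeta(x,x')$ and the critical value $\Phi(x,x')$.

Suppose $z_*=\zeta(x_*,x_*')$ lies in a fixed compact subset of $Z$, and $\ell=|x_*-x_*'|$. If $x,x'$ are within $\eta\ll\ell$ of $x_*,x_*'$, then $\varphi$ changes by $O(\eta)$ in $C^2$. Hence $\zeta(x,x')$ exists and
$$\zeta(x,x')=z_*+O(\eta/\ell),\qquad \Phi(x,x')=\varphi_{x,x'}(z_*)+O(\eta^2/\ell)=\Phi(x_*,x_*')+O(\eta).\tag{2.3}$$

## 3. Two analytic lemmas

Let $\Lambda_R=R\Lambda(R\,\cdot)$, with $R$ dyadic, be real even Littlewood–Paley kernels on $\mathbb R$ with frequencies in $R/2\le|r|\le2R$. The first lemma is a curved version of Orponen's radial projection estimate [O].

**Lemma 3.1.** *There is $\epsilon_0>0$ with the following property. If $\mathcal B\subset[0,1)^2\times Z$ is Borel and its sections $\mathcal B_x$ are open with $|\mathcal B_x|\le\eta$, then*
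$$(\mu_1\times\mu_2)\{(x,y):\zeta(x,y)\in\mathcal B_x\}\lesssim\eta^{\epsilon_0}.$$
*The same holds with $\mathcal B_y$ in place of $\mathcal B_x$.*

*Proof.* Take $0\le\beta\in C_c^\infty(Z)$ equal to 1 near $J_0$. Let $f_i$ be the image of $\beta(z)\,d\mu_i(x)\,dz$ under $(x,z)\mapsto(z,\partial_z\psi_i(x,z))$. Let $f_{i,R}$ be its convolution with $\Lambda_R$ in the second variable. Write $\Lambda*\Lambda=\Theta'$ with $\Theta$ Schwartz. Then
$$\|f_{i,R}\|_2^2=\iint\!\int\beta^2\,R\,\Theta'(R\varphi'_{x,x'})\,dz\,d\mu_i(x)\,d\mu_i(x').$$
The inner integral is $O(R(1+R|x-x'|)^{-2})$. This is immediate in the first alternative of (2.1) with $k=1$. In the second, write $R\Theta'(R\varphi')=(\Theta(R\varphi'))'/\varphi''$ and integrate by parts once.

The Frostman condition gives $\|f_{i,R}\|_2^2\lesssim R^{-\sigma}$. Also $\|f_{i,R}\|_\infty\lesssim R$. Summing over $R$, we get $f_i\in L^2\cap L^{2+\sigma/2}$.

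Define $f\le f_1$ like $f_1$, with the extra factor $1_{\mathcal B}$. Then $\|f\|_1\lesssim\eta$, so $\|f\|_2\lesssim\eta^{\epsilon_0}$ by interpolation. If $\zeta(x,y)\in\mathcal B_x$, then
$$\liminf_{\epsilon\to0}\ \epsilon^{-1}\int_{\mathcal B_x}\beta^2\,1_{\{|\partial_z\psi_1(x,z)-\partial_z\psi_2(y,z)|<\epsilon\}}\,dz\gtrsim1 .$$
By Fatou's lemma and Cauchy–Schwarz, the measure of such pairs is $\lesssim\|f\|_2\|f_2\|_2$. The other statement is symmetric. ∎

We need stationary phase for $(x,x')\in Q\times Q'$ in two situations.

* The *top pair*: $Q=Q'=[0,1)^2$, $\varphi=\psi_1(x,\cdot)-\psi_2(x',\cdot)$ and $\ell=1$.
* An *inner pair*: $Q,Q'\subset[0,1)^2$ are equal dyadic squares whose distance $\ell$ is at least their side, and $\varphi=\varphi_{x,x'}$.

Call a function of $(x,x',z)$ *uniformly smooth* if all its derivatives are $O(1)$ on $\frac32Q\times\frac32Q'\times Z$ after $Q,Q'$ are rescaled to unit size. The function $\varphi/\ell$ is uniformly smooth.

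**Lemma 3.2.** *Fix a compact interval $J\subset Z$. There are differential operators $T_k,T_k'$ in $z$, of order at most $2k$ and with uniformly smooth coefficients, such that for smooth $B$ supported in $J$, for $\lambda=r\ell\ge1$ and for every $L$,*
$$\lambda^{1/2}\int e^{ir\varphi}B\,dz=e^{ir\Phi}\sum_{k<L}\lambda^{-k}(T_kB)(\zeta)+O(\lambda^{-L}\|B\|_{C^{2L+2}}),\tag{3.1}$$
$$e^{ir\Phi}B(\zeta)=\lambda^{1/2}\sum_{k<L}\lambda^{-k}\int e^{ir\varphi}\,T_k'B\,dz+O(\lambda^{-L}\|B\|_{C^{2L+2}}).\tag{3.2}$$
*Terms involving $\zeta$ are read as zero when $\zeta$ does not exist.*

*Proof.* Where $\zeta$ exists, $|\varphi''|\approx\ell$ on $Z$. So there is a Morse coordinate $u$ on $Z$, with uniformly bounded derivatives and $\partial_zu\approx1$, such that $\varphi=\Phi\pm\ell u^2/2$. For $F\in C_c^\infty(\mathbb R)$,
$$\lambda^{1/2}\int e^{\pm i\lambda u^2/2}F(u)\,du=c_\pm\int e^{\mp i\xi^2/2\lambda}\widehat F(\xi)\,d\xi,\qquad c_\pm\neq0 .$$
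Expanding the exponential gives (3.1).

For (3.2), let $F(u)=B(z(u))$, and apply the identity to the function with Fourier transform $\widehat F(\xi)\sum_{k<L}(\pm i\xi^2/2\lambda)^k/k!$. The right side becomes a nonzero constant times $F(0)$, up to the stated error.

Multiply the operators by $\chi(\zeta)$, where $\chi\in C_c^\infty(Z)$ equals 1 near $J$. They then extend smoothly by zero. If there is no critical point near $J$, then $|\varphi'|\gtrsim\ell$ on $J$ by (2.1), and (3.1) follows by integration by parts. ∎

## 4. The multiscale estimates

Let $(\psi,\mu)$ be one of the two pairs $(\psi_i,\mu_i)$. Fix a large integer $h$, depending only on $\sigma$, and put $n=h^2$. Let $\rho$ be a small negative power of 2. Implicit constants may depend on $h$, but not on $\rho$. *Negligible* means $O(\rho^L)$ with $L$ as large as we wish.

### Types

Let $Q_j(x)$ be the dyadic square of side $\rho^j$ containing $x$. For $\mu$-almost every $x$, define integers $m_j$ by
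$$\rho^{m_j+1}<\mu(Q_j(x))\le\rho^{m_j}.$$
The *type* of $x$ records, for $0\le j\le n$, the number $m_j$ and the parities of the two grid coordinates of $Q_j(x)$. A type is *tame* if $m_{j+1}\le m_j+3$ for all $j$.

There are $O(1)$ tame types. A point of any other type has $\mu(Q_{j+1}(x))<\rho^3\mu(Q_j(x))$ for some $j$. Such points have total mass at most $n\rho$.

Fix a tame type that occurs. Let $X_t$ be the set of points whose type agrees with it for $j\le t$. The squares of side $\rho^t$ making up $X_t$ are the *cells of depth $t$*. Distinct ones are at least $\rho^t$ apart. Put
$$A_j=m_j-j,\qquad A[a,b]=\min_{a\le j\le b}A_j .$$
For small $\rho$, tameness and the Frostman condition give
$$A_0=0,\qquad|A_{j+1}-A_j|\le2,\qquad A_j\ge\sigma j-2.\tag{4.1}$$

### Tests

A *test* is a pair of integers $\tau=(j,a)$ with $a\ge1$ and $[j-a,j+a]\subset[0,n]$. Let $U$ be a cell of depth $j$, with centre $x_U$. Let $G_\tau(U)$ be the set of $z\in Z$ satisfying both of the following.

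**(T)** For each integer $c\in[j-a,j]$, the depth-$c$ ancestor of $U$ contains at most $\rho^{A[c,j]-A_j-4}$ cells $U'$ of depth $j$ with $|\varphi'_{x_U,x_{U'}}(z)|<\rho^{j-1}$.

**(P)** $(\mu\times\mu)\{(x,y)\in(U\cap X_{j+a})^2:|\varphi_{x,y}(z)|<\rho^{j+a-1}\}\le\rho^{a+A[j,j+a]-A_j-4}\mu(U)^2$.

The set $Z\setminus G_\tau(U)$ is open, by lower semicontinuity. We claim that
$$|Z\setminus G_\tau(U)|\lesssim\rho.\tag{4.2}$$

For (T), at most $\rho^{m_i-m_j-1}$ cells $U'$ have their last common ancestor with $U$ at depth $i<j$. They are at distance at least $\rho^{i+1}$ from $U$. By (2.2), they contribute $O(\rho^{A_i-A_j-3})$ to the $z$-integral of the count. The cell $U$ itself contributes $O(1)$.

For (P), the pairs whose last common cell has depth $i\in[j,j+a)$ have mass at most $\rho^{m_i-m_j-1}\mu(U)^2$. By (2.2), they contribute $O(\rho^{a+A_i-A_j-3}\mu(U)^2)$ to the $z$-integral. Pairs in one cell of depth $j+a$ obey this bound with $i=j+a$. Markov's inequality now gives (4.2).

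### Two energies

Let $t\le n$, and let $\mathcal T$ be a set of tests with $j+a\le t$. Write $a(\mathcal T)$ for the largest $a$ that occurs, and $\mathcal T_{>c}$ for the set of tests in $\mathcal T$ with $j>c$.

By *bounds* we mean a compact interval $J\subset Z$ and constants $K,K_0,K_1,\ldots\ge1$, all independent of $\rho$. Call $z$ *admissible for $x$* if $x\in X_t$, $z\in J$, and $z$ is within $K\rho^a$ of $G_\tau(Q_j(x))$ for every $\tau=(j,a)\in\mathcal T$.

An *amplitude* for $(t,\mathcal T)$ is a function
$$b(x,z)=g(x)\beta(z)\prod_{\tau=(j,a)\in\mathcal T}b_\tau(Q_j(x),z)$$
such that:

* $g$ is Borel and $|g|\le1_{X_t}$;
* $\beta$ is supported in $J$ and $|\beta^{(k)}|\le K_k$;
* $b_\tau(U,\cdot)$ is supported within $K\rho^a$ of $G_\tau(U)$, and $|\partial_z^kb_\tau|\le K_k\rho^{-ak}$.

By the Leibniz rule, $\rho^{k\,a(\mathcal T)}\partial_z^kb$ is a sum of $O(1)$ amplitudes, with larger bounds. By mollification there is a *standard* amplitude, with larger bounds, which takes values in $[0,1]$ and equals 1 whenever $z$ is admissible for $x$.

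For a cell $P$ of depth $c\le t$, put
$$u_P(r,z)=\int_Pe^{ir\psi(x,z)}b(x,z)\,d\mu(x),\qquad S_P(r)=\frac1{\mu(P)}\int|u_P(r,z)|^2dz .$$
The first energy is
$$\mathcal M(c,t,\mathcal T)=\sup_{P,\,b}\int_{\rho^{-t-2}/K}^{K\rho^{-t-3}}S_P(r)^2\,r\,dr .$$
On $P$, the factors $b_\tau$ with $j\le c$ are bounded functions of $z$ alone. Therefore
$$\mathcal M(c,t,\mathcal T)\lesssim\mathcal M(c,t,\mathcal T_{>c}).\tag{4.3}$$

For a positive measure $\omega$ on $\mathbb R$, put $\langle\omega\rangle_\eta=\eta^{-1}(\omega\times\omega)\{|s-s'|\le\eta\}$. Testing against the Fejér kernel and its Fourier transform shows that, whenever $|\omega'|\le\omega$,
$$\int_{|r|\le1/\eta}|\widehat{\omega'}|^2\,dr\lesssim\langle\omega\rangle_\eta\lesssim\int_{|r|\le1/\eta}|\widehat\omega|^2\,dr.\tag{4.4}$$
In particular, $\langle\omega\rangle_{\eta'}\lesssim\langle\omega\rangle_\eta\le(\eta'/\eta)\langle\omega\rangle_{\eta'}$ for $\eta\le\eta'$.

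*Siblings* are distinct cells $Q,Q'$ of a depth $l\ge1$ with the same parent. Their distance $\ell$ lies in $[\rho^l,2\rho^{l-1}]$. Let $\mathcal G\subset Q\times Q'$ be the set of pairs for which $\zeta$ exists and is admissible for both points. Let $\omega=\Phi_*((\mu\times\mu)|_{\mathcal G})$. The second energy is
$$\mathcal E(l,t,\mathcal T)=\sup_{Q,Q'}\frac{\langle\omega\rangle_{\rho^{t+3}}}{\rho^l\mu(Q)\mu(Q')}.$$

We write $X\preceq Y$ if, for any bounds used in $X$, there are bounds for $Y$ such that $X\lesssim Y$ for small $\rho$, up to a negligible error. Only $O(1)$ such inequalities will be chained together.

### The reductions

**Lemma 4.1 (left cut).** *If $\tau=(j,a)\in\mathcal T$, $j-a\le c<j$ and $j+a(\mathcal T)\le t$, then*
$$\mathcal M(c,t,\mathcal T)\preceq\rho^{A[c,j]-A_j-4}\,\mathcal M(j,t,\mathcal T_{>j}).$$

*Proof.* Choose a smooth weight $0\le w(r)\le r$ with $|w^{(k)}|\lesssim r^{1-k}$. We require that $w(r)=r$ on the range of integration, and that $w$ is supported in the corresponding range for $2K$. Take a nonnegative smooth partition of unity $\chi_\theta$ on $J$, adapted to intervals $\theta$ of length $\rho^{j-c}$.

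Fix intervals $\theta_1,\theta_2$ with centres $z_1,z_2$. Write $u_P=\sum u_U$ over the cells $U\subset P$ of depth $j$, and expand
$$\iiint|u_P(r,z)u_P(r,z')|^2\chi_{\theta_1}(z)\chi_{\theta_2}(z')w(r)\,dz\,dz'\,dr .$$
The terms are indexed by two pairs $(U_1,U_2)$ and $(U_1',U_2')$. We keep only cells $U_i,U_i'$ on which $b$ does not vanish identically for $z\in\theta_i$.

Let $\varphi_i=\varphi_{x_{U_i},x_{U_i'}}$. On $U_i\times U_i'\times\theta_i$, the functions $\varphi$ and $\varphi'$ differ from $\varphi_i(z_i)$ and $\varphi_i'(z_i)$ by $O(\rho^j)$. For a large constant $C$, a term is negligible unless
$$|\varphi_1'(z_1)|,\quad|\varphi_2'(z_2)|,\quad|\varphi_1(z_1)+\varphi_2(z_2)|\ \le\ C\rho^j.\tag{4.5}$$
Indeed, if one of the first two conditions fails, then $|\varphi'|\ge\rho^j$ on that interval. The higher derivatives of $\varphi$ are $O(\rho^c)$, and $j-c\le a(\mathcal T)$. So each integration by parts in that variable gains $(r\rho^{j+a(\mathcal T)})^{-1}\lesssim\rho^2$. If the third condition fails, integrate by parts in $r$.

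The relation (4.5) between the two pairs is symmetric. Fix $(U_1,U_2)$. The point $z_1$ is within $O(\rho^{j-c})$ of some $z_*\in G_\tau(U_1)$, and (4.5) gives $|\varphi_1'(z_*)|\lesssim\rho^j$. By (T), there are at most $H=\rho^{A[c,j]-A_j-4}$ choices of $U_1'$. Then (4.5) determines $(\psi,\partial_z\psi)(x_{U_2'},z_2)$ up to $O(\rho^j)$. By (2.1) with $k=0$, this leaves $O(1)$ choices of $U_2'$.

Apply $2|pq|\le|p|^2+|q|^2$ to each remaining term, and sum over $\theta_1,\theta_2$. Up to a negligible error,
$$\int S_P^2\,w\,dr\lesssim H\int\Big(\sum_U\frac{\mu(U)}{\mu(P)}S_U\Big)^2w\,dr .$$
Minkowski's inequality and (4.3) finish the proof. ∎

**Lemma 4.2 (right cut).** *Let $(j,a)\in\mathcal T$, with $j+a=t$ and $1\le l\le j-a$. Let $\mathcal T'\subset\mathcal T$ consist of tests $(j',a')$ with $[j'-a',j'+a']\subset[l,j]$. Then*
$$\mathcal E(l,t,\mathcal T)\preceq\rho^{A[j,t]-A_j-7}\,\mathcal E(l,j,\mathcal T').$$

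*Proof.* Let $\mathcal G'$ be the union of the products $U\times U'$ of depth-$j$ cells that meet $\mathcal G$. In such a product, choose a pair in $\mathcal G$, with critical point $z_*$. Since $2j-l\ge t$, (2.3) shows that on $U\times U'$
$$\zeta=z_*+O(\rho^{j-l}),\qquad\Phi(x,x')=\psi(x,z_*)-\psi(x',z_*)+O(\rho^t),$$
and that $\Phi$ varies by $O(\rho^j)$. So $\mathcal G'$ lies in the set of pairs defining $\mathcal E(l,j,\mathcal T')$, for larger bounds. Put $\omega'=\Phi_*((\mu\times\mu)|_{\mathcal G'})\ge\omega$.

Let $p_k$ be the mass of the set of $x\in U\cap X_t$ with $\psi(x,z_*)\in[k\rho^t,(k+1)\rho^t)$. For $x,y\in U$, moving $z$ by $K\rho^a$ changes $\varphi_{x,y}(z)$ by $O(\rho^t)$. Hence (P) gives
$$\sum_kp_k^2\le\rho^aH\mu(U)^2,\qquad H=\rho^{A[j,t]-A_j-4}.$$
The same holds for $U'$. By Cauchy–Schwarz, for every $s$, the part of $\mathcal G\cap(U\times U')$ where $|\Phi-s|\le\rho^t$ has mass $\lesssim\rho^aH\mu(U)\mu(U')$. Summing over the products gives
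$$\omega([s-\rho^t,s+\rho^t])\lesssim\rho^aH\,\omega'([s-C\rho^j,s+C\rho^j]).$$
Integrating against $\omega\le\omega'$, we obtain
$$\langle\omega\rangle_{\rho^{t+3}}\le\rho^{-3}\langle\omega\rangle_{\rho^t}\lesssim\rho^{-3}H\langle\omega'\rangle_{C\rho^j}\lesssim\rho^{-3}H\langle\omega'\rangle_{\rho^{j+3}}.\qquad∎$$

**Lemma 4.3.** *If $c<t$ and $2a(\mathcal T)\le t-c$, then*
$$\mathcal M(c,t,\mathcal T)\preceq\mathcal M(c+1,t,\mathcal T_{>c+1})+\rho^{-4}\mathcal E(c+1,t,\mathcal T).$$

*Proof.* Expanding over the children of $P$ gives
$$S_P=\sum_Q\frac{\mu(Q)}{\mu(P)}S_Q+\frac1{\mu(P)}\sum_{Q\ne Q'}\int u_Q\overline{u_{Q'}}\,dz .$$
Minkowski's inequality and (4.3) handle the first sum.

For a term of the second sum, apply (3.1) with $B=b(x,\cdot)\overline{b(x',\cdot)}$. Here $\lambda^{-1}\rho^{-2a(\mathcal T)}\lesssim\rho$, so the error is negligible. Each main term has modulus $\lesssim(r\ell)^{-1/2}|\int e^{irs}d\omega_k(s)|$, where $\omega_k$ is independent of $r$ and $|\omega_k|\le\omega$. By (4.4), its $L^2(r\,dr)$ norm over our range is
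$$\lesssim\big(\mu(Q)\mu(Q')\,\mathcal E(c+1,t,\mathcal T)\big)^{1/2}.$$
Finally, $\sum_{Q,Q'}(\mu(Q)\mu(Q'))^{1/2}\le\rho^{-2}\mu(P)$. ∎

**Lemma 4.4.** *Let $Q,Q'$ be siblings of depth $l$, let $b,b'$ be amplitudes for $(t,\mathcal T)$, and suppose $2a(\mathcal T)\le t-l$. Then*
$$\int_{\rho^{-t-2}}^{\rho^{-t-3}}\Big|\iint_{Q\times Q'}e^{ir\Phi}b(x,\zeta)b'(x',\zeta)\,d\mu\,d\mu\Big|^2dr\preceq\ell\,\mu(Q)\mu(Q')\,\mathcal M(l,t,\mathcal T).$$
*This also holds for the top pair, with $l=0$. In that case each side has its own phase, measure, type and tests, and $\mathcal M$ is replaced by the geometric mean of the two energies.*

*Proof.* Apply (3.2) to $B=b(x,\cdot)b'(x',\cdot)$. Since $\lambda^{-1}\rho^{-2a(\mathcal T)}\le\rho^2$, the error is negligible. Expand $T_k'B$ by the Leibniz rule. The factor $\lambda^{-k}$ absorbs the growth of the derivatives of $b$ and $b'$.

Cut off each uniformly smooth coefficient outside $Q\times Q'$, and expand it in a Fourier series in the rescaled variables $(x,x')$. On $Q\times Q'$ this writes it as $\sum_\kappa c_\kappa(z)e_\kappa(x)e'_\kappa(x')$, with $|e_\kappa|=|e_\kappa'|=1$ and $\sum_\kappa\|c_\kappa\|_\infty\lesssim1$. Absorb $e_\kappa,e'_\kappa$ into the amplitudes.

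By Cauchy–Schwarz in $z$, the double integral is bounded by a sum, with summable coefficients, of terms
$$\big(r\ell\,\mu(Q)\mu(Q')\,S_Q(r)S_{Q'}(r)\big)^{1/2}.$$
The amplitudes in these terms are independent of $r$ and have common bounds. Apply Minkowski's inequality, and then Cauchy–Schwarz in $r$. ∎

**Lemma 4.5.** *If $1\le l<t$, $2a(\mathcal T)\le t-l$, and $\mathcal T'\subset\mathcal T$ consists of tests with $j+a\le t-1$, then*
$$\mathcal E(l,t,\mathcal T)\preceq\mathcal E(l,t-1,\mathcal T')+\rho^{-1}\mathcal M(l,t,\mathcal T).$$

*Proof.* Take a standard amplitude $b$. Let $\tilde\omega\ge\omega$ be the image under $\Phi$ of $b(x,\zeta)b(x',\zeta)\,d\mu\,d\mu$ on $Q\times Q'$. By (4.4),
$$\langle\omega\rangle_{\rho^{t+3}}\lesssim\langle\tilde\omega\rangle_{\rho^{t+2}}+\int_{\rho^{-t-2}}^{\rho^{-t-3}}|\widehat{\tilde\omega}|^2dr .$$
The measure $\tilde\omega$ is dominated by the one defining $\mathcal E(l,t-1,\mathcal T')$, for larger bounds. For the integral, use Lemma 4.4 and $\ell\le2\rho^{l-1}$. ∎

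## 5. The induction and the proof of Theorem 2.1

Call a test $(j,a)$ *valid* if $a\ge h$ and $j$ is the leftmost minimum point of $A$ on $[j-a+h,j+a-h]$. Let $\mathcal T[c,t]$ be the set of valid tests with $[j-a,j+a]\subset[c,t]$.

Call $j$ *deep* if $(j,a)$ is valid for some $a\ge2h$. Two deep points $j<j'$ are more than $h$ apart, since otherwise $A_j\le A_{j'}<A_j$.

For $0\le c\le t\le n$ with $t-c\ge4h$, put
$$V(c,t)=A[c,t-2h]+A[c+2h,t],$$
$$\nu(c,t)=\frac{t-c}h+\#\{\text{deep points in }(c,t]\}\le2h,$$
$$W(c,t)=V(c,t)-12\,\nu(c,t)-30h .$$
When the interval shrinks, neither summand of $V$ decreases and $\nu$ does not increase. So $W$ does not decrease.

**Proposition 5.1.** *Let $t-c\ge4h$. For all bounds, the following hold.*

1. *$\mathcal M(c,t,\mathcal T)\lesssim\rho^{W(c,t)}$ whenever $\mathcal T\supset\mathcal T[c,t]$ consists of valid tests with $j>c$ and $j+a\le t$.*
2. *$\mathcal E(c,t,\mathcal T[c,t])\lesssim\rho^{W(c,t)-1}$ if $c\ge1$.*

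*Proof.* We use induction on $t-c$.

Suppose $t-c\le10h$. Since $S_P\lesssim\mu(P)\le\rho^{c+A_c}$, the trivial estimates give $\mathcal M\lesssim\rho^{2A_c-20h-6}$ and $\mathcal E\le\rho^{2A_c-10h-3}$. These suffice, because $V\le2A_c+4h$ by (4.1).

Now let $t-c>10h$. Part 2 follows from Lemma 4.5, part 1 for $[c,t]$, and part 2 for $[c,t-1]$. So it remains to prove part 1.

*Case 1: $2a(\mathcal T)>t-c$.* Choose $(j,a)\in\mathcal T$ with $a=a(\mathcal T)$. Then $j-a\le t-2a<c$, so Lemma 4.1 applies. Also $t-j\ge a>5h$. The point $j$ is deep, so $\nu(j,t)\le\nu(c,t)-1$. By the induction hypothesis for $[j,t]$, it suffices to show
$$V(j,t)-V(c,t)\ge A_j-A[c,j].\tag{5.1}$$
If $c\ge j-a+h$, the right side is zero by validity. Otherwise $t<c+2a<j+a+h$, and validity gives $A[j,t-2h]=A_j$. Since $A[c,t-2h]\le A[c,j]$, (5.1) follows.

In the remaining cases $2a(\mathcal T)\le t-c$. Let $j$ be the leftmost minimum point of $A$ on $[c+h,t-h]$, and let $a=\min(j-c,t-j)$. Then $(j,a)\in\mathcal T[c,t]$.

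*Case 2: $2j\le c+t$.* Here $j-a=c$ and $j+a(\mathcal T)\le t$, so Lemma 4.1 applies. We have $t-j>5h$. We also have $\nu(j,t)\le\nu(c,t)-1$, because $j-c\ge h$. Again $A[j,t-2h]=A_j$, so (5.1) holds and we conclude as before.

*Case 3: $2j>c+t$.* Here $j+a=t$, $c+1\le j-a$ and $j-c-1\ge4h$. Apply Lemma 4.3, then Lemma 4.2 with $\mathcal T'=\mathcal T[c+1,j]$, and then the induction hypothesis. This gives
$$\mathcal M(c,t,\mathcal T)\lesssim\rho^{W(c+1,t)}+\rho^{W(c+1,j)+A[j,t]-A_j-12}.$$
We have $A[c+1+2h,j]=A_j$ and $A[c+2h,t]\le A[j,t]$. Hence
$$V(c+1,j)-V(c,t)\ge A_j-A[j,t].$$
Also $\nu(c+1,j)\le\nu(c,t)-1$, because $t-j\ge h$. So both exponents are at least $W(c,t)$. ∎

**The power gain.** Let $k_1=\lceil\sigma n/8\rceil$, and let $k$ minimize $A$ on $[k_1,n]$. By (4.1), $\sigma k-2\le A_k\le2k_1$. So $k\le n/2$ if $h$ is large. Put
$$\mathcal T_*=\{(k,k)\}\cup\mathcal T[k,n].$$
Then $a(\mathcal T_*)\le n/2$. Apply Lemma 4.1 with $c=0$ and $j=k$, followed by Proposition 5.1. Since $V(k,n)\ge2A_k$, the resulting exponent is
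$$A[0,k]-A_k-4+W(k,n)\ \ge\ A_k-6-54h\ \ge\ \sigma^2h^2/8-8-54h .$$
Fix $h$ so large that this is at least 2. Then, for every tame type,
$$\mathcal M(0,n,\mathcal T_*)\lesssim\rho^2.\tag{5.2}$$

**Proof of Theorem 2.1.** Let $\omega=\Phi_*(\mu_1\times\mu_2)$. Given a large dyadic $R$, choose $\rho$ with $[R/2,2R]\subset[\rho^{-n-2},\rho^{-n-3}]$.

For each tame type of $\mu_i$, take a standard amplitude for $(n,\mathcal T_*)$ with $J=J_0$. Let $B_i$ be the sum of these amplitudes. Distinct types occupy disjoint sets, so $0\le B_i\le1$. Put
$$\omega_\rho=\Phi_*\big(B_1(x,\zeta)B_2(y,\zeta)\,d\mu_1(x)\,d\mu_2(y)\big).$$
The weight equals 1 unless one of the points has a type that is not tame, or $\zeta$ fails one of its $O(1)$ tests. By (4.2) and Lemma 3.1, the total mass of $\omega-\omega_\rho$ is $\lesssim\rho+\rho^{\epsilon_0}$.

Lemma 4.4 for the top pair and (5.2) give $\|\Lambda_R*\omega_\rho\|_2\lesssim\rho$. Thus on each bounded interval $I$,
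$$\|\Lambda_R*\omega\|_{L^1(I)}\lesssim\rho+\rho^{\epsilon_0}\lesssim R^{-\epsilon_1}$$
for some $\epsilon_1>0$. The Littlewood–Paley series of $\omega$ therefore converges in $L^1_{\rm loc}$, so $\omega$ is absolutely continuous. ∎

## 6. Proof of Theorem B

This section is independent of Sections 2–5.

Take an $\alpha$-Frostman measure $\mu$ on $E$. Consider closed balls $B,X$ with rational centres and radii such that $\mu(B)>0$ and
$$(y-x)\cdot(y'-x)>0\qquad\text{for all }x\in X,\ y,y'\in B.$$
Every point of $\mathbb R^d$ lies in such an $X$. So it suffices to treat the pins $x\in X$ for one such pair. Replace $\mu$ by its normalized restriction to $B$. Fix a compact interval $T$ containing the 1-neighbourhood of all possible values $N(y-x)$.

Let $\kappa$ be a real even Schwartz function whose Fourier transform is compactly supported and equals 1 near 0. Put $\kappa_j=2^j\kappa(2^j\cdot)$, and
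$$I_j(Y)=I_j(Y;x,t)=\int_Y\kappa_j(N(y-x)-t)\,d\mu(y),\qquad F_j=I_{j+1}-I_j .$$

Fix $m$ with $m\sigma>3(d+1)$. Let $s,\eta>0$ be small, with $d\eta<s<\sigma/2$. Put
$$g(j)=\lfloor\eta j\rfloor,\qquad\delta=2^{-j},\qquad r=2^{-g(j)}.$$
Let $\mathcal D_l$ be the family of dyadic cubes of side $2^{-l}$ meeting $B$. For $D\in\mathcal D_{g(j)}$, put
$$G_j(D;x,t)=\sum_{l=g(j)}^j\ \sum_{D'\in\mathcal D_l,\ D'\subset D}F_j(D';x,t)^2 .$$
Call $D$ *bad at time $j$* if $G_j(D;x,t)\ge\delta^{2s}$.

Write $e(y)=(y-x)/|y-x|$. Cubes $D_i\in\mathcal D_{g(j)}$ are *separated* if the sets $e(D_i\cap B)$ are pairwise at least $r$ apart.

**Lemma 6.1.** *For separated $D_1,\dots,D_m$ and any $t_1,\dots,t_m$,*
$$\mathbb E\prod_{i=1}^mG_j(D_i;x,t_i)\lesssim\delta^{m\sigma}r^{-C},\qquad C=C(m,d).$$

*Proof.* Condition on all the forms in (1.1) except $P=P_m$. Bound the density of $P$ by a smooth function $\chi$ supported in the doubled ball. Put
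$$f_i(y)=(\kappa_{j+1}-\kappa_j)(N(y-x)-t_i).$$
After expanding the squares, we must integrate
$$\Omega=\int\chi(P)\prod_{i=1}^mf_i(y_i)f_i(y_i')\,dP$$
over $y_i,y_i'\in D_i$, against $\mu^{2m}$ and a weight of size at most $(j+1)^m$.

The directions $e(y)$ have pairwise positive scalar products. So for two directions $e,e'$ there is a unit linear form that vanishes at $e'$ and has size $\gtrsim|e-e'|$ at $e$. We use products of such forms, completed to degree $2m$ by a power of $\langle e,\cdot\rangle$. Let $\epsilon=\delta r^{-2m}$. There are three cases.

Suppose $|e(y_i)-e(y_i')|\ge\epsilon$ for some $i$. Then some unit $W\in\mathcal P_m$ vanishes at the other $2m-1$ directions and satisfies $|W(e(y_i))|\gtrsim\epsilon r^{2m-2}=\delta r^{-2}$. Along lines parallel to $W$, only $\chi$ and $f_i(y_i)$ vary. The frequencies of $\kappa_{j+1}-\kappa_j$ have size $\approx\delta^{-1}$, so those of $f_i(y_i)$ along such a line have size $\gtrsim r^{-2}$. Hence $\Omega=O(\delta^L)$ for every $L$.

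Suppose $|e(y_i)-e(y_i')|<\epsilon$ but $|y_i-y_i'|\ge C_1\epsilon$ for some $i$, with $C_1$ large. By homogeneity, $|N(y_i-x)-N(y_i'-x)|\ge\epsilon$ on the support of $\chi$. The rapid decay of $\kappa$ again gives $\Omega=O(\delta^L)$.

The remaining tuples have $|y_i-y_i'|<C_1\epsilon$ for all $i$, and total mass $\lesssim\epsilon^{m\alpha}$. Bound each $f_i(y_i')$ by $O(\delta^{-1})$. Choose unit $W_i\in\mathcal P_m$ vanishing at $e(y_k)$ for $k\ne i$, with $|W_i(e(y_i))|\gtrsim r^{m-1}$. Average over the translations $P\mapsto P+\sum u_iW_i$, with $u\in[0,1]^m$. Each factor $|f_i(y_i)|$ depends only on $u_i$, and its integral in $u_i$ is $O(r^{1-m})$. So $|\Omega|\lesssim\delta^{-m}r^{-m^2}$, which proves the lemma. ∎

**Lemma 6.2.** *If $s$ and $\eta$ are small enough, then almost surely the following hold for all large $j$ and all $x\in X$.*

*(a) For each $t\in T$, only $O(1)$ cubes are bad at time $j$.*

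*(b) There is a union $Y_j=Y_j(x)$ of cubes of $\mathcal D_{g(j)}$, with $\mu(Y_j)\lesssim r^\sigma$, such that every other cube $D\in\mathcal D_{g(j)}$ has $\int_TG_j(D;x,t)\,dt\lesssim\delta^{4s}$.*

*Proof.* Take $\delta^3$-nets in $X$ and $T$. Consider the event that, for some net points $x,t$ and some separated $m$-tuple, either $\prod_iG_j(D_i;x,t)$ or $\prod_i\int_TG_j(D_i;x,t')\,dt'$ is at least $\delta^{4ms}$. By Lemma 6.1, its probability is
$$\lesssim\delta^{m\sigma-3(d+1)-4ms}\,r^{-C-dm}.$$
This is summable in $j$ for small $s,\eta$. By Borel–Cantelli, almost surely the event fails for all large $j$.

At net points, the cubes with $G_j\ge\delta^{4s}$ then contain no separated $m$-tuple. Taking a maximal separated subfamily shows that they lie within $O(r)$ of fewer than $m$ rays from $x$. The same holds for the cubes with $\int_TG_j\ge\delta^{4s}$. Such a neighbourhood of rays has mass $O(r^\sigma)$.

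The function $G_j^{1/2}$ is $O(j\delta^{-2})$-Lipschitz in $(x,t)$. Passing to the nearest net points therefore changes it by $O(j\delta)\le\delta^{2s}$. This proves (b). It also shows that, for any $(x,t)$, the bad cubes lie within $O(r)$ of fewer than $m$ rays.

By the decay of $\kappa$, a bad cube contains a point with $|N(y-x)-t|\le r$. Since $N$ grows linearly along rays, (a) follows. ∎

Fix a norm $N$ as in Lemma 6.2, and fix $x\in X$. The rest of the proof is deterministic.

**Step 1: finding an interval.** For a large $j_0$, put $H_i=\mathbb R^d\setminus\bigcup_{j_0\le p<i}Y_p$. Then
$$I_{i+1}(H_{i+1})-I_i(H_i)=F_i(H_{i+1})-I_i(H_i\setminus H_{i+1}).$$
By (b), the $L^1(T)$ norm of the right side is $\lesssim2^{(d\eta-2s)i}+2^{-\sigma g(i)}$, which is summable. Also $\int_TI_{j_0}(\mathbb R^d)\,dt\to1$ as $j_0\to\infty$. So for large $j_0$, the functions $I_i(H_i)$ converge almost everywhere on $T$, and the limit is positive on a set of positive measure.

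By (b) again, the set of $t\in T$ for which some cube outside $Y_i$ is bad at time $i$ has measure $\lesssim2^{(d\eta-2s)i}$. Almost every $t$ lies in only finitely many of these sets.

Hence there are $c>0$ and an interior point $t_0$ of $T$ such that, for every large $J$, the following hold at $t=t_0$:

* $I_J(H_J)>c$;
* for $g(J)\le i<J$, no cube meeting $H_J$ is bad at time $i$.

For fixed $J$, these are open conditions on $t$. So they hold on an interval $T_J\subset T$ around $t_0$.

**Step 2: every point of the interval is a distance.** Fix $t\in T_J$. Put $Z_J=H_J$. For $j\ge J$, obtain $Z_{j+1}$ from $Z_j$ by deleting the cubes that are bad at time $j$. Then
$$I_{j+1}(Z_{j+1})-I_j(Z_j)=F_j(Z_{j+1})-I_j(Z_j\setminus Z_{j+1}).\tag{6.1}$$
The first term is a sum over $O(r^{-d})$ cubes that are not bad. It is therefore $O(2^{(d\eta-s)j})$.

By (a), the second term is a sum over $O(1)$ cubes $D\in\mathcal D_l$, where $l=g(j)$ and $D\subset Z_j$. For $l\le i<j$, the ancestor of $D$ in $\mathcal D_{g(i)}$ was not bad at time $i$. This holds by Step 1 if $i<J$, and by construction if $i\ge J$. Hence $|F_i(D)|\le2^{-si}$. The Frostman condition gives $|I_l(D)|\lesssim2^{-\sigma l}$. So
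$$|I_j(D)|\le|I_l(D)|+\sum_{l\le i<j}|F_i(D)|\lesssim2^{-s\,g(j)}.$$

The increments (6.1) thus obey a summable bound that is independent of $J$ and $t$. For large $J$ we get $I_j(Z_j)\ge c/2$ for all $j\ge J$.

If $t$ were not of the form $N(y-x)$ with $y\in E$, then compactness and the decay of $\kappa$ would give $I_j(Z_j)\to0$. So the pinned distance set contains $T_J$. ∎

The proof uses the randomness of only one form $P_m$, with $m(\dim E-1)>3(d+1)$. For a given dimension, a finite-dimensional family of norms therefore suffices.

## 7. Sharpness

We use the standard dimension formulas for Cantor sets with rapidly increasing scales, and the product inequality [F, Chapters 4 and 7]. Write $\|u\|$ for the distance from $u$ to $\mathbb Z$.

**The threshold 1 is sharp.** For rapidly increasing $q_k$, the set $\{u\in[0,1]:\|q_ku\|\le1/k\text{ for all }k\}$ has dimension 1, and its difference set is null. Placing it on a line or a short geodesic shows that Theorems A and B both fail at dimension 1.

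**Theorem A cannot be upgraded to intervals.** We use Valtr's parabolic norm, with unit ball $|y_2|+y_1^2\le1$. For rapidly increasing primes $q_k$, let $E$ consist of the points of $[0,1]^2$ that lie within $1/(kq_k^2)$ of $q_k^{-1}\mathbb Z\times q_k^{-2}\mathbb Z$, coordinatewise, for every $k$. Then $\dim E\ge3/2$.

A vector $y$ has norm $t>0$ exactly when $t|y_2|+y_1^2=t^2$. Let $t=a/b$ in lowest terms, with $b>1$. For $y\in E-E$, the left side is within $O(1/(kq_k^2))$ of $(bq_k^2)^{-1}\mathbb Z$. For large $k$, the right side is at least $1/(b^2q_k^2)$ from that lattice. So the distance set omits a dense set.

**Random ellipses do not suffice in Theorem B.** Let $q_k$ increase rapidly, and put $n_k=q_k^3\log^2q_k$. Let $E$ consist of the points $u^{-1/2}(1,\theta)$, with $\theta\in[0,1]$ and $u\in[1,2]$, such that for every $k$
$$\|q_k\theta\|\le q_k/(kn_k),\qquad\|n_ku\|\ge1/4 .$$
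Then $\dim E\ge4/3$. We claim that $Q(E)$ has empty interior for almost every positive definite quadratic form $Q$.

Write $Q(1,\theta)=a_0+a_1\theta+a_2\theta^2$. Then $1/\lambda\in Q(E)$ exactly when $\lambda Q(1,\theta)=u$ for some $(\theta,u)$ as above. This is impossible if, for some large $k$,
$$\|\lambda n_ka_iq_k^{-i}\|\le q_k^{-i}/20\qquad(i=0,1,2),\tag{7.1}$$
because (7.1) gives $\|n_k\lambda Q(1,\theta)\|\le3/20+O(1/k)$.

Take smooth probability densities $\chi$ and $b$, supported in a given interval of $\lambda$'s and in $(-1/20,1/20)$ respectively. Let $b_i$ be the 1-periodization of $q_k^ib(q_k^i\,\cdot)$. Expand
$$\int\chi(\lambda)\prod_{i=0}^2b_i(\lambda n_ka_iq_k^{-i})\,d\lambda$$
using the Fourier series of the $b_i$. The zero frequency contributes 1.

A frequency $(\nu_0,\nu_1,\nu_2)$ with $\nu_i\neq0$ contributes, in $L^1_{\rm loc}(da)$, at most $O(q_k^i/(n_k|\nu_i|))$ times its coefficient $\prod_l|\widehat b(\nu_l/q_k^l)|$. These contributions sum to $O(q_k^3\log q_k/n_k)$, which tends to zero. Hence, for almost every $Q$, every rational interval of positive $\lambda$'s contains a solution of (7.1) for infinitely many $k$. This proves the claim.
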